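\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cK}{\mathcal K}
\newcommand{\cC}{\mathcal C}
\newcommand{\V}{\operatorname{V}}

\title{The sum--difference inequality for convex bodies characterizes simplices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that $\V_n(K-L)\le 2^{-n}\binom{2n}{n}\V_n(K+L)$ for all convex bodies $K,L\subset\R^n$. This answers a question of Litvak in every dimension. For $n\ge2$, nontrivial equality occurs only for two translates of one simplex. We give two proofs, which also extend Schneider's higher-order difference body inequality to arbitrarily many distinct bodies. In addition, we prove the Rogers--Shephard inequality for the mixed volumes of two bodies and determine its equality cases.
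\end{abstract}

\maketitle

\section{Introduction}

The Rogers--Shephard inequality \cite{RS57} bounds the volume of the difference body $DK=K-K$ of a convex body $K\subset\R^n$ by
\begin{equation}\label{eq:RS}
\V_n(DK)\le\binom{2n}{n}\V_n(K).
\end{equation}
Among full dimensional bodies, simplices are the only equality cases. Since $\V_n(K+K)=2^n\V_n(K)$, one can read \eqref{eq:RS} as a comparison between the difference and the sum of two equal sets. Comparisons of this kind are a basic subject of additive combinatorics, and they make sense for two unrelated sets as well. The following question of Litvak, recorded by Fradelizi, Madiman and Zvavitch \cite{FMZ24}, asks whether unrelated convex bodies can do any worse than equal ones.

\begin{conjecture}\label{conj}
For all convex bodies $K,L\subset\R^n$,
\begin{equation}\label{eq:Lit}
\V_n(K-L)\le\frac1{2^n}\binom{2n}{n}\V_n(K+L).
\end{equation}
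\end{conjecture}

The planar case was proved in \cite{FMZ24}. In general dimension, Ruzsa's triangle inequality gives \eqref{eq:Lit} with the constant $2^n$, which is too large by a factor of order $\sqrt n$.

Sharp inequalities of this type have recently advanced quickly. Langharst and Wang \cite{LW26} showed that simplices are singled out by the B\'ezout inequality for mixed volumes. One of their arguments is modelled on Chakerian's proof of \eqref{eq:RS}. Kotrbat\'y and Mouamine \cite{KM26} proved Godbersen's inequality $\V_n(K[k],-K[n-k])\le\binom nk\V_n(K)$, a termwise refinement of \eqref{eq:RS}. Its equality cases and its higher-order version were then obtained in \cite{FKMW26,FPS26}. Applied term by term to two bodies, the argument of \cite{KM26} gives \eqref{eq:Lit} with the constant $\binom{n}{\lfloor n/2\rfloor}$. This is still larger than the conjectured one by a factor tending to $\sqrt2$.

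We prove Conjecture~\ref{conj} as the first case of an inequality for any number of bodies. For $K_0,\dots,K_m\subset\R^n$, put
\[
D(K_0,\dots,K_m)=\{(x_1-x_0,\dots,x_m-x_0):x_i\in K_i\}\subset\R^{mn}.
\]
Schneider \cite[Satz 2]{S70} proved that for a single full dimensional convex body,
\begin{equation}\label{eq:Sch}
\V_{mn}(D(K,\dots,K))\le\binom{(m+1)n}{n}\V_n(K)^m,
\end{equation}
with equality if and only if $K$ is a simplex.

\begin{theorem}\label{thm1}
Let $n\ge2$ and $m\ge1$. All convex bodies $K_0,\dots,K_m\subset\R^n$ satisfy
\begin{equation}\label{eq:main}
\V_{mn}(D(K_0,\dots,K_m))\le\frac{1}{(m+1)^{mn}}\binom{(m+1)n}{n}\V_n(K_0+\dots+K_m)^m .
\end{equation}
If $K_0+\dots+K_m$ is full dimensional, equality holds if and only if all the $K_i$ are translates of the same $n$-dimensional simplex.
\end{theorem}

The case $m=1$ is Conjecture~\ref{conj}, and the case of equal bodies is \eqref{eq:Sch}. The theorem also gives the sharp comparison for every intrinsic volume $V_j$.

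\begin{corollary}\label{cor}
For convex bodies $K,L\subset\R^n$ and $1\le j\le n$,
\[
V_j(K-L)\le 2^{-j}\binom{2j}{j}V_j(K+L),
\]
and the constant is best possible.
\end{corollary}

A second way of admitting distinct bodies in \eqref{eq:RS} is to polarize it:
\begin{equation}\label{eq:mixed}
\V_n(DK_1,\dots,DK_n)\le\binom{2n}{n}\V_n(K_1,\dots,K_n).
\end{equation}
We prove this for two bodies with arbitrary multiplicities, in a form that allows further reference bodies.

\begin{theorem}\label{thm2}
Let $a,b\ge0$ be integers with $k=a+b\le n$. Let $K,L\subset\R^n$ be convex bodies, and let $\cC$ be any $(n-k)$-tuple of convex bodies. Then
\begin{align}
\V_n(-K[a],-L[b],\cC)&\le\binom nk\V_n(K[a],L[b],\cC),\label{eq:G}\\
\V_n(DK[a],DL[b],\cC)&\le\binom{n+k}{k}\V_n(K[a],L[b],\cC).\label{eq:D}
\end{align}
If $k=n$, $a,b\ge1$, and $K,L$ are full dimensional, then equality holds in \eqref{eq:D} if and only if $K$ and $L$ are positively homothetic simplices.
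\end{theorem}

We do not settle \eqref{eq:mixed} for arbitrary tuples. The point at which our argument is limited to two bodies is indicated at the end of Section~\ref{sec:mixed}.

Both theorems begin with the idea of Kotrbat\'y and Mouamine \cite{KM26}, used in higher order in \cite{FKMW26}. One lifts the mixed volume to a product space and replaces a diagonal copy of a body by the product containing it. In those papers the diagonal body is $K$ itself. Here it is a free parameter, and our contribution lies in how it is chosen and how the resulting bound is estimated. For Theorem~\ref{thm1} we take the Minkowski sum of all the bodies. For Theorem~\ref{thm2} we take a tuple that maximizes a mixed volume after a suitable dilation.

Section~\ref{sec:prelim} collects the tools. Section~\ref{sec:sum} contains the two proofs of \eqref{eq:main}, and Section~\ref{sec:mixed} proves Theorem~\ref{thm2}.

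\section{Preliminaries}\label{sec:prelim}

Our reference for convexity is \cite{Sch14}. We write $\cK^n$ for the nonempty compact convex subsets of $\R^n$ and $\cK^n_n$ for those with interior points. The symbol $K[j]$ stands for $j$ copies of $K$.

\subsection{Mixed volumes}
The mixed volume $\V_n$ is symmetric, translation invariant, Minkowski multilinear, monotone and continuous. It is positive when all its arguments lie in $\cK^n_n$. For an $(n-1)$-tuple $\mathcal A$,
\begin{equation}\label{eq:area}
\V_n(M,\mathcal A)=\frac1n\int_{\mathbb S^{n-1}}h_M\,dS_{\mathcal A},
\end{equation}
where the mixed area measure $S_{\mathcal A}$ is nonnegative and has barycenter $0$.

By the Alexandrov--Fenchel inequality, the sequence
\begin{equation}\label{eq:AF}
i\longmapsto\V_n(K[i],L[k-i],\cC),\qquad 0\le i\le k,
\end{equation}
is log-concave. In particular, for $C\in\cK^n_n$ and $K\in\cK^n$,
\begin{equation}\label{eq:power}
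\V_n(K[j],C[n-j])\le p^j\,\V_n(C),\qquad p=\frac{\V_n(K,C[n-1])}{\V_n(C)} .
\end{equation}
(For $K$ without interior points, this follows by continuity.) The case $j=n$ is Minkowski's first inequality. For $n\ge2$ and $K\in\cK^n_n$, it is an equality only if $K$ is a translate of $pC$ \cite[Thm.~7.2.1]{Sch14}.

We also use the general Brunn--Minkowski theorem \cite[Thm.~7.4.5]{Sch14}: for a fixed tuple $\cC$, the function $P\mapsto\V_N(P[d],\cC)^{1/d}$ is concave on $\cK^N$.

Finally, every $K\in\cK^n_n$ satisfies
\begin{equation}\label{eq:asym}
-K\subseteq sK+x\quad\text{for some }x\in\R^n\text{ and }s\le n,
\end{equation}
and one can take $s<n$ unless $K$ is a simplex \cite[\S6.1]{Gru63}.

\subsection{Projection along the diagonal}
Let $E\subset\R^N$ be an $n$-dimensional subspace. If $A_1,\dots,A_n\subset E$, then \cite[Thm.~5.3.1]{Sch14} gives
\begin{equation}\label{eq:proj}
\binom Nn\V_N(A_1,\dots,A_n,M_1,\dots,M_{N-n})
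=\V_n(A_1,\dots,A_n)\,\V_{N-n}(P_{E^\perp}M_1,\dots,P_{E^\perp}M_{N-n}).
\end{equation}
Now take $N=(m+1)n$. Define $\Delta:\R^n\to\R^N$ and $\pi:\R^N\to\R^{mn}$ by
\[
\Delta x=(x,\dots,x),\qquad \pi(x_0,\dots,x_m)=(x_1-x_0,\dots,x_m-x_0).
\]

\begin{lemma}\label{lem:diag}
For $C_1,\dots,C_n\in\cK^n$ and $M_1,\dots,M_{mn}\in\cK^N$,
\[
\binom Nn\V_N(\Delta C_1,\dots,\Delta C_n,M_1,\dots,M_{mn})
=\V_n(C_1,\dots,C_n)\,\V_{mn}(\pi M_1,\dots,\pi M_{mn}).
\]
\end{lemma}

\begin{proof}
The linear map $x\mapsto(x_0,\pi x)$ has determinant $1$, so it preserves mixed volumes. It sends $\Delta C_i$ to $C_i\times\{0\}$. Apply \eqref{eq:proj} with $E=\R^n\times\{0\}$.
\end{proof}

\section{Sums and differences}\label{sec:sum}

Throughout this section, $N=(m+1)n$ and
\[
P=K_0\times\dots\times K_m,\qquad D=\pi P=D(K_0,\dots,K_m).
\]
The coefficient of $t^n$ in a polynomial $f$ is denoted by $[t^n]f$.

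\subsection{A bound with a free body}

\begin{proposition}\label{p:free}
For every $C\in\cK^n$,
\[
\V_n(C)\V_{mn}(D)\le\binom Nn\V_N(C^{m+1}[n],P[mn])=[t^n]\prod_{i=0}^m\V_n(K_i+tC).
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:diag}, the left side equals $\binom Nn\V_N(\Delta C[n],P[mn])$. The inequality therefore follows from $\Delta C\subseteq C^{m+1}$ and monotonicity. For the identity, compare the coefficients of $t^n$ in
\[
\V_N(P+tC^{m+1})=\prod_{i=0}^m\V_n(K_i+tC).\qedhere
\]
\end{proof}

From now on we take
\[
C=K_0+\dots+K_m .
\]
If $\V_n(C)=0$, the $K_i$ lie in parallel hyperplanes, and both sides of \eqref{eq:main} vanish. We may therefore assume $C\in\cK^n_n$.

\subsection{First proof: symmetrizing the factors}

\begin{proof}[First proof of \eqref{eq:main}]
Let $\sigma$ be the cyclic permutation of the $m+1$ factors of $\R^N$. It is orthogonal and fixes $C^{m+1}$. Hence the concave function
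\[
\Phi(M)=\V_N(C^{m+1}[n],M[mn])^{1/(mn)}
\]
satisfies $\Phi(\sigma M)=\Phi(M)$. Our choice of $C$ gives
\[
\frac1{m+1}\sum_{j=0}^m\sigma^jP=\frac1{m+1}\,C^{m+1}.
\]
By concavity and homogeneity,
\[
\Phi(P)^{mn}\le(m+1)^{-mn}\,\Phi(C^{m+1})^{mn}=(m+1)^{-mn}\V_n(C)^{m+1}.
\]
Insert this in Proposition~\ref{p:free} and divide by $\V_n(C)$.
\end{proof}

\subsection{Second proof and the equality cases}
The second proof records the relative sizes of the bodies, and this leads to the equality cases. Set
\[
p_i=\frac{\V_n(K_i,C[n-1])}{\V_n(C)}\ge0 .
\]
By multilinearity, $p_0+\dots+p_m=1$.

\begin{proposition}\label{p:refined}
We have
\[
\V_{mn}(D)\le\V_n(C)^m\;[t^n]\prod_{i=0}^m(p_i+t)^n .
\]
If all $p_i$ are positive and equality holds, then each $K_i$ is a translate of $p_iC$.
\end{proposition}

\begin{proof}
Expand the product in Proposition~\ref{p:free} and apply \eqref{eq:power} to every factor:
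\begin{align*}
\V_n(C)\V_{mn}(D)
&\le\sum_{j_0+\dots+j_m=n}\ \prod_{i=0}^m\binom n{j_i}\V_n(K_i[n-j_i],C[j_i])\\
&\le\V_n(C)^{m+1}\sum_{j_0+\dots+j_m=n}\ \prod_{i=0}^m\binom n{j_i}p_i^{\,n-j_i}.
\end{align*}
The last sum is the stated coefficient.

Suppose that equality holds and that all $p_i>0$. Every factor in the last line is then positive, so each application of \eqref{eq:power} must be an equality. For each $i$ there is a term with $j_i=0$, because $m\ge1$. Thus $\V_n(K_i)=p_i^n\V_n(C)>0$. The equality case of Minkowski's first inequality shows that $K_i$ is a translate of $p_iC$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
The coefficient in Proposition~\ref{p:refined} is the elementary symmetric polynomial of degree $mn$ in $N$ nonnegative numbers, namely the $p_i$, each repeated $n$ times. Their mean is $1/(m+1)$. Maclaurin's inequality gives
\[
[t^n]\prod_{i=0}^m(p_i+t)^n\le\binom{N}{mn}(m+1)^{-mn},
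\]
which proves \eqref{eq:main} again.

Since $mn\ge2$, equality in Maclaurin's inequality forces $p_0=\dots=p_m=1/(m+1)$. If \eqref{eq:main} is an equality, Proposition~\ref{p:refined} therefore shows that all the $K_i$ are translates of $K=C/(m+1)$.

For such a family, $D$ is a translate of $D(K,\dots,K)$, and \eqref{eq:main} reduces to \eqref{eq:Sch}. Hence equality holds precisely when $K$ is a simplex. This proves both directions.
\end{proof}

For two bodies, Proposition~\ref{p:refined} is the following refinement of \eqref{eq:Lit}:
\[
\V_n(K-L)\le\V_n(K+L)\sum_{j=0}^n\binom nj^2p^j(1-p)^{n-j},
\qquad p=\frac{\V_n(K,(K+L)[n-1])}{\V_n(K+L)} .
\]

\begin{proof}[Proof of Corollary~\ref{cor}]
By Kubota's formula, $V_j(M)$ is a fixed multiple of the average of $\V_j(P_EM)$ over all $j$-dimensional subspaces $E$. Apply \eqref{eq:Lit} in $E$ to $P_EK$ and $P_EL$, and average. (For $j=1$, inequality \eqref{eq:Lit} is an identity.) Equality is attained when $K=L$ is a $j$-dimensional simplex.
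\end{proof}

\section{Mixed volumes of difference bodies}\label{sec:mixed}

For a tuple $(C_1,\dots,C_n)$ and $I\subseteq\{1,\dots,n\}$, we write $C_I=(C_i)_{i\in I}$.

\subsection{The inequalities}
We first need the polarized form of the argument in \cite{KM26}.

\begin{lemma}\label{lem:polar}
Let $\mathcal A=(A_1,\dots,A_k)$, $\mathcal B=(B_1,\dots,B_{n-k})$ and $(C_1,\dots,C_n)$ be tuples in $\cK^n$. Then
\[
\V_n(C_1,\dots,C_n)\,\V_n(-A_1,\dots,-A_k,\mathcal B)
\le\sum_{|I|=k}\V_n(\mathcal A,C_{I^c})\,\V_n(C_I,\mathcal B).
\]
\end{lemma}

\begin{proof}
Take $m=1$, and put $\iota_0x=(x,0)$ and $\iota_1x=(0,x)$. Then $\pi\iota_0A_j=-A_j$ and $\pi\iota_1B_j=B_j$. By Lemma~\ref{lem:diag}, the left side is
\[
\binom{2n}n\V_{2n}(\Delta C_1,\dots,\Delta C_n,\iota_0\mathcal A,\iota_1\mathcal B).
\]
Replace each $\Delta C_i$ by the larger body $\iota_0C_i+\iota_1C_i$ and expand. A term vanishes unless exactly $n$ of its bodies lie in each coordinate copy of $\R^n$. In the remaining terms, $\iota_1C_i$ is chosen for $i$ in a set $I$ of size $k$. By \eqref{eq:proj}, such a term contributes $\V_n(\mathcal A,C_{I^c})\V_n(C_I,\mathcal B)$.
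\end{proof}

\begin{proof}[Proof of \eqref{eq:G} and \eqref{eq:D}]
By continuity, we may assume that all the bodies are full dimensional. Put
\[
Q_i=\V_n(K[i],L[k-i],\cC),\qquad P_j=\V_n(K[j],L[n-j]).
\]
The sequence $(Q_i)$ is positive and log-concave by \eqref{eq:AF}. So there is $\lambda>0$ for which $\lambda^iQ_i$ is largest at $i=a$. Both sides of \eqref{eq:G} have the same homogeneity in $K$, so we may replace $K$ by $\lambda K$. After this replacement,
\[
Q_a=\max_iQ_i .
\]

Choose $j$ with $P_j$ maximal, and let $(C_1,\dots,C_n)=(K[j],L[n-j])$. Apply Lemma~\ref{lem:polar} with $\mathcal A=(K[a],L[b])$ and $\mathcal B=\cC$. In each summand, the first factor is one of $P_0,\dots,P_n$ and the second is one of $Q_0,\dots,Q_k$. Therefore
\[
P_j\,\V_n(-K[a],-L[b],\cC)\le\binom nkP_jQ_a ,
\]
which is \eqref{eq:G}.

Now expand the left side of \eqref{eq:D} by multilinearity. For each $s$ there are $\binom ks$ terms in which exactly $s$ of the first $k$ bodies are reflected. Bound each term by \eqref{eq:G}, treating its unreflected copies of $K$ and $L$ as additional reference bodies. The total constant is
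\[
\sum_{s=0}^k\binom ks\binom ns=\binom{n+k}{k}.\qedhere
\]
\end{proof}

\subsection{The equality cases}

\begin{proof}[End of the proof of Theorem~\ref{thm2}]
For positively homothetic simplices, equality follows from the equality case of \eqref{eq:RS}.

Conversely, assume equality in \eqref{eq:D}, with $a+b=n$, $a,b\ge1$ and $K,L\in\cK^n_n$. Then every term of the expansion above attains its bound. In particular, with $\mathcal A=(K[a-1],L[b])$,
\begin{equation}\label{eq:one}
\V_n(-K,\mathcal A)=n\V_n(K,\mathcal A)>0 .
\end{equation}
By \eqref{eq:asym} and monotonicity, $K$ is a simplex.

Translate $K$ so that its vertices $v_0,\dots,v_n$ sum to zero. For a unit vector $u$, the numbers $\langle u,v_i\rangle$ sum to zero. Hence $h_{-K}(u)\le nh_K(u)$, with equality only if $n$ of these numbers equal $h_K(u)$, that is, only if $u$ is an outer facet normal of $K$.

By \eqref{eq:area} and \eqref{eq:one}, the measure $S_{\mathcal A}$ is thus concentrated on the $n+1$ facet normals. These normals satisfy just one linear relation, up to scaling. Since $S_{\mathcal A}$ has barycenter $0$, it is a positive multiple of $S_{K[n-1]}$. Integrating $h_L$ and $h_K$ against the two measures gives
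\[
\frac{P_{a-1}}{P_a}=\frac{P_{n-1}}{P_n},\qquad\text{where }P_j=\V_n(K[j],L[n-j]).
\]
The same argument with $K$ and $L$ interchanged shows that $L$ is a simplex and that $P_{a+1}/P_a=P_1/P_0$.

Write $r_j=P_{j+1}/P_j$. We have shown that $r_{a-1}=r_{n-1}$ and $r_a=r_0$. By \eqref{eq:AF} the sequence $(r_j)$ is nonincreasing, so
\[
r_0=r_a\le r_{a-1}=r_{n-1}\le r_0 .
\]
Thus $(P_j)$ is a geometric progression. Minkowski's first inequality is then an equality for $K$ and $L$, and the two simplices are positively homothetic.
\end{proof}

The restriction to two bodies enters only in the choice of $\lambda$: any prescribed term of a positive log-concave sequence can be made maximal by a dilation. The mixed volumes of three or more bodies need not be log-concave as a function of the vector of multiplicities. This step is then unavailable, and we leave \eqref{eq:mixed} open in general.

\begin{thebibliography}{9}

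\bibitem{FMZ24}
M.~Fradelizi, M.~Madiman and A.~Zvavitch, \emph{Sumset estimates in convex geometry}, Int. Math. Res. Not. IMRN (2024).

\bibitem{FPS26}
O.~Friedland, E.~Putterman and M.~Szusterman, \emph{The equality case in Godbersen's inequality and its generalizations}, arXiv:2610.04527.

\bibitem{FKMW26}
F.~Fry\v{s}, J.~Kotrbat\'y, M.~A.~Mouamine and S.~Wang, \emph{Higher-order Godbersen inequality and a characterization of simplices via the face lattice}, arXiv:2610.06806.

\bibitem{Gru63}
B.~Gr\"unbaum, \emph{Measures of symmetry for convex sets}, Proc. Sympos. Pure Math. 7, Amer. Math. Soc., 1963, 233--270.

\bibitem{KM26}
J.~Kotrbat\'y and M.~A.~Mouamine, \emph{Godbersen's conjecture and the $L_p$-Rogers--Shephard inequality}, arXiv:2607.20387.

\bibitem{LW26}
D.~Langharst and S.~Wang, \emph{The B\'ezout inequality for mixed volumes characterizes simplices}, arXiv:2609.20380.

\bibitem{RS57}
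C.~A.~Rogers and G.~C.~Shephard, \emph{The difference body of a convex body}, Arch. Math. 8 (1957), 220--233.

\bibitem{S70}
R.~Schneider, \emph{Eine Verallgemeinerung des Differenzenk\"orpers}, Monatsh. Math. 74 (1970), 258--272.

\bibitem{Sch14}
R.~Schneider, \emph{Convex Bodies: The Brunn--Minkowski Theory}, 2nd expanded ed., Cambridge University Press, 2014.

\end{thebibliography}

\end{document}
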